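\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill\rule{2mm}{2mm}\medbreak}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\F}{{\mathcal F}}

\begin{document}
\title{Uniformization of Parabolic Stein Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the Monge-Amp\`ere foliation of a Stein manifold which is parabolic in the sense of Stoll is always holomorphic. No nondegeneracy is assumed, and the leaves may be hyperbolic. It follows that the exhaustion is real analytic and is the pull-back of a Hermitian form on an algebraic cone by a multivalued map with unitary monodromy. In particular, a simply connected Stein manifold is parabolic if and only if it is a finite branched cover of $\C^n$.
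\end{abstract}

\section{Introduction}

Let $M$ be a connected noncompact complex manifold of dimension $n>1$. A {\sl parabolic exhaustion} of $M$ is a proper $C^\infty$ function $\tau\colon M\to[0,\infty)$ such that, on $M_*=\{\tau>0\}$, the function $u=\log\tau$ satisfies
\[
dd^cu\geq0,\qquad (dd^cu)^n=0 .
\]
Manifolds with such an exhaustion are the domains of the value distribution theory of Griffiths-King and Stoll (\cite{GK}, \cite{St1}). The basic example is $\tau=|\pi|^2$, where $\pi\colon M\to\C^n$ is a finite holomorphic map. Thus every affine algebraic manifold is parabolic. The uniformization problem asks what the other examples are.

Stoll (\cite{St2}) proved that if $dd^c\tau>0$ everywhere, then $(M,\tau)$ is $(\C^n,|z|^2)$. Other proofs are due to Burns and Wong (\cite{Burns}, \cite{Wong}). Patrizio and Patrizio-Spiro (\cite{Pat}, \cite{PS}) weakened the regularity at the zero of $\tau$, keeping $dd^c\tau>0$ elsewhere. Kalka and Patrizio (\cite{KP1}, \cite{KP2}) treated certain degenerate solutions under finite type conditions, and with them Burns' problem on homogeneous polynomials. For the related question of algebraic embeddings see \cite{Foote}, \cite{BL}, \cite{Song}. Strict plurisubharmonicity fails in the basic example as soon as $\pi$ is ramified, and a priori a smooth $\tau$ could degenerate to infinite order, or on an open set.

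Here we solve the uniformization problem for all Stein manifolds. We show (Theorem \ref{main}) that on the universal cover every parabolic exhaustion has the form
\[
\tau=\sum_{i,j=1}^r h_{i\bar j}F_i\overline{F_j},\qquad F\colon\widetilde M\to Y\subset\C^r ,
\]
where $Y$ is an $n$-dimensional algebraic cone, $h$ is a Hermitian form which is positive on $Y\setminus\{0\}$, and $F$ is a holomorphic map with discrete fibers and unitary monodromy. If $\pi_1(M)$ is finite, it follows that $M$ is a finite branched cover of $\C^n$.

The main point is to show that the foliation annihilated by $dd^cu$ is holomorphic. The obstruction is the twist tensor of Bedford and Burns (\cite{BB}). It vanishes when the leaves are covered by affine spaces, by the curvature estimate of Burns (\cite{Burns}) and its extension by Kalka and Patrizio (\cite{KP3}). This does not apply to degenerate exhaustions, whose generic leaf can be a disk. Indeed, on parabolic manifolds which are not Stein the twist need not vanish. Examples of both phenomena are given at the end of the paper.

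We argue instead with the holonomy. In Section 2 we show that the foliation as a whole is recurrent, so that amenable linear holonomy forces the twist to vanish. In Section 3 we show that almost every leaf reaches a zero of $\tau$ through an exceptional divisor, on which the smoothness of $\tau$ produces a finite dimensional space of functions. In Section 4 we prove that the infinitesimal symmetries of the transverse geometry have their Hamiltonians in this space. A finite dimensional Poisson algebra on a compact manifold is of compact type, and this gives amenability. In Section 5 we cross the degeneracy locus by applying a Rad\'o type argument to Wronskians of $\tau$.

The reduction of the holonomy to a stabilizer follows the method of Furstenberg and Zimmer (\cite{Zimmer}), and the continuation of $F$ is Calabi's rigidity argument (\cite{Calabi}). We use that $\tau$ is unbounded. Bounded exhaustions, which Stoll's theorem also covers, are not considered.

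\section{Twist and recurrence for the foliation of a parabolic manifold}

We normalize $dd^c=i\partial\bar\partial$ and put $m=n-1$. We shall use three times the following consequence of Siu's theorem on the analyticity of the upper level sets of Lelong numbers (\cite{Siu}):
\begin{quote}
(S) \ if $\varphi\geq0$ is locally Lipschitz on a connected complex manifold, $\varphi\not\equiv0$, and $\log\varphi$ is plurisubharmonic, then $\{\varphi=0\}$ is a proper analytic subset.
\end{quote}
Indeed, the Lelong number of $\log\varphi$ is at least $1$ at every zero.

If $M$ is Stein, (S) shows that $\tau$ has finitely many zeros. There is at least one. Otherwise, for $\psi$ strictly plurisubharmonic and $\varepsilon$ small, $u-\varepsilon\psi$ would have a local minimum, where $dd^cu>0$. {\sl From now on we assume only that the zero set of $\tau$ is finite and not empty.} On $M_*$ set
\[
\theta=dd^cu,\qquad \mu=du\wedge d^cu\wedge\theta^m=\frac{(dd^c\tau)^n}{n\tau^n},
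\]
\[
U=\{dd^c\tau>0\}\subset\Omega=\{\theta^m\neq0\}.
\]
Since $d^cu\wedge\theta^m$ is closed, $u_*\mu=\kappa\,dt$ for a constant $\kappa$. Fix disjoint coordinate balls centered at the zeros, and $t_0$ such that they contain $\{u\leq t_0\}$. In the ball about a zero $q$ we have likewise $u_*\mu=\kappa_q\,dt$ for $t<t_0$, and $\kappa=\sum\kappa_q$. Each $\kappa_q$ is positive: on an arbitrarily small ball about $q$, the function $\tau-\varepsilon|z|^2$ has an interior minimum for $\varepsilon$ small, so that $U$ accumulates at $q$.

On $\Omega$ the kernel of $\theta$ defines the Monge-Amp\`ere foliation $\F$ (\cite{BK}). Its leaves are Riemann surfaces, along which $u$ is harmonic and the derivatives $\partial u/\partial z_j$ are holomorphic. The form $\theta$ descends to a symplectic form on the local leaf spaces. In particular Stokes' theorem may be applied along the leaves and integrated against $\theta^m$, for data which are only measurable in the transverse direction. Put
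\[
{\mathcal E}(\chi)=\int d\chi\wedge d^c\chi\wedge\theta^m .
\]

\begin{Lem}\label{cutoff}
There are $\chi_j\in C^\infty_c(\Omega)$ such that $\chi_j\to1$ pointwise and ${\mathcal E}(\chi_j)\to0$. If $A\subset\Omega$ is a measurable union of leaves, then $u_*(1_A\mu)$ is a constant multiple of $dt$.
\end{Lem}
\begin{pf}
Let $\delta\geq0$ be the trace of $\theta^m$ for a Hermitian metric. It is smooth on $M_*$, and $\Omega=\{\delta>0\}$. On compact subsets of $M_*$ we have $|\theta^m|\leq C\delta$ and, as for every nonnegative $C^2$ function, $|d\delta|^2\leq C\delta$. Let $\psi_\varepsilon=\psi(\delta/\varepsilon)$, with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$. Both $|d\psi_\varepsilon|^2|\theta^m|$ and $|d\psi_\varepsilon||\theta^m|$ are locally bounded uniformly in $\varepsilon$, and are supported in $\{\varepsilon\leq\delta\leq2\varepsilon\}$. Hence they tend to $0$ in $L^1_{loc}(M_*)$.

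If $\varphi\in C_c^\infty(\R)$ equals $1$ near $0$, then ${\mathcal E}(\varphi(u/j))=O(1/j)$. We take $\chi_j=\varphi(u/j)\psi_{\varepsilon_j}$ with $\varepsilon_j\to0$ fast enough.

For any $\varphi\in C_c^\infty(\R)$, Stokes' theorem along the leaves gives
$\int_Ad(\varphi(u)\psi_\varepsilon)\wedge d^cu\wedge\theta^m=0$. In the limit $\int_A\varphi'(u)\,d\mu=0$, which is the second claim.
\end{pf}

Let $N$ be the real normal bundle of $\F$. It has a complex structure $J$, a norm $|v|^2=\theta(v,Jv)$, and a flat connection along the leaves given by the linear holonomy. In suitable holomorphic coordinates $(\zeta,c)$ the plaques are graphs $c=c(\zeta,\sigma)$, holomorphic in $\zeta$ and smooth in a transverse parameter $\sigma$. In a parallel frame the $(1,0)$-forms of $J$ are spanned by $d_\sigma c(\zeta,\sigma)$, so they vary holomorphically with $\zeta$. The derivative of $J$ along the leaves is the twist tensor. If it vanishes on an open set, then the first integrals $c(\zeta_0,\sigma)$ are holomorphic there, and so is $\F$.

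\begin{Lem}\label{siegel}
If $v\neq0$ is a parallel section of $N$ on a plaque, then $|v|^{-2}$ is superharmonic. Moreover $|v|$ is constant if and only if $Jv$ is parallel.
\end{Lem}
\begin{pf}
Choose parallel symplectic coordinates $(x,y)$ on $N$ with $v=(e_1,0)$. The complex linear coordinates are $x+Zy$, where $Z(\zeta)$ is a holomorphic symmetric matrix with $T={\rm Im}\,Z>0$, and the norm is $(x+Zy)^*T^{-1}(x+Zy)$. Thus
\[
|v|^{-2}=1/(T^{-1})_{11}=\min\{\xi^tT\xi:\ \xi\in\R^m,\ \xi_1=1\}
\]
is a minimum of harmonic functions. With $y=T^{-1}e_1$ one computes
\[
\partial_\zeta\partial_{\bar\zeta}|v|^2=\tfrac12(Z'y)^*T^{-1}(Z'y).
\]
If $|v|$ is constant, then $Z'y=0$. Hence $y$ and $Zy$ are constant, and so is $Jv=(-({\rm Re}\,Z)y,y)$. The converse is clear.
\end{pf}

The vectors $v$ for which $Jv$ is parallel form a complex subspace $N^0_x\subset N_x$. Let $N^1_x$ be its $\theta$-orthogonal complement. Both depend measurably on $x$, and both are parallel, by analyticity along the leaves. The twist vanishes along the leaf of $x$ exactly when $N^1_x=0$.

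\begin{Prop}\label{recurrence}
Let $A\subset\{N^1\neq0\}$ be a measurable union of leaves. Suppose that there is a measurable parallel family of probability measures $\nu_x$ on the real projective spaces ${\bf P}(N^1_x)$, $x\in A$. Then $A$ has Lebesgue measure zero.
\end{Prop}
\begin{pf}
For $v$ parallel put $\ell_v=\log|v|^2$. Its derivatives along the leaf depend only on the line of $v$, and $dd^c\ell_v\geq d\ell_v\wedge d^c\ell_v$ by Lemma \ref{siegel}. The leafwise forms
\[
\eta=\int d^c\ell_v\,d\nu(v),\qquad \gamma=\int d\ell_v\wedge d^c\ell_v\,d\nu(v)
\]
are well defined on $A$, are bounded on compact subsets of $\Omega$, and satisfy $d\eta\geq\gamma$. Therefore
\[
\int_A\chi_j^2\,\gamma\wedge\theta^m\leq-2\int_A\chi_j\,d\chi_j\wedge\eta\wedge\theta^m
\leq2\,{\mathcal E}(\chi_j)^{1/2}\Big(\int_A\chi_j^2\,\gamma\wedge\theta^m\Big)^{1/2}.
\]
By Lemma \ref{cutoff} and Fatou's lemma, $\gamma=0$ almost everywhere on $A$. On almost every plaque of $A$, therefore, $\nu$-almost every $v$ has constant norm. This is impossible, since $N^0\cap N^1=0$. So almost no plaque lies in $A$.
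\end{pf}

\section{The leaves near a zero of the exhaustion}

We work in the coordinate ball about a zero $q$, which we take as origin. The first lemma is a case of the tameness of H\"older weights (\cite{BFJ}).

\begin{Lem}\label{loj}
Near $0$ one has $\tau\geq c|z|^{2l}$ for some $c>0$ and some integer $l$.
\end{Lem}
\begin{pf}
The germs $g$ with $|g|^2\tau^{-2n-1}$ locally integrable form a coherent ideal sheaf (\cite{Nadel}), which is trivial off $0$. By the Nullstellensatz, $|z|^{2l}\tau^{-2n-1}$ is integrable near $0$ for some $l$. On the ball of center $z$ and radius $\varepsilon\tau(z)$ we have $\tau\leq2\tau(z)$, and the distance from $0$ is at least $|z|/2$. Integrating over this ball gives $|z|^{2l}/\tau(z)\leq C$.
\end{pf}

Let $\mu_t$ be $|t|^{-1}$ times the restriction of $\mu$ to the part of $\{t<u<t_0\}$ in the ball. Its mass tends to $\kappa_q$ as $t\to-\infty$.

\begin{Prop}\label{divisors}
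There are a projective birational morphism $\pi\colon X\to\C^n$, with $X$ smooth, and finitely many prime divisors $E\subset\pi^{-1}(0)$, such that the lifts of $\mu_t$ converge weakly to a measure $\mu_\infty$ of mass $\kappa_q$ carried by these divisors. It charges each $E$, but no nowhere dense complex analytic subset of an open subset of $E$.
\end{Prop}
\begin{pf}
The density of $\mu$ is a constant times $D\tau^{-n}$, where $D=\det(\tau_{j\bar k})$. By Lemma \ref{loj}, if $D',\tau'$ are Taylor polynomials of $D,\tau$ of high order, then $D\tau^{-n}-|D'|\tau'^{-n}$ and $u-\log\tau'$ are bounded near $0$. So we may use $|D'|$ and $\tau'$ to compute the limit of $\mu_t$.

By Hironaka's theorem (\cite{Hir}) there is a proper birational morphism from a smooth real variety $X'$ to $\R^{2n}$ such that $D'$, $\tau'$ and the Jacobian are locally monomials times units. In such a chart the density is $\prod|y_i|^{c_i}$ times a positive function, with $c_i\in{\bf Z}$. The mass of $\{\tau'>e^t\}$ is $O(|t|)$. Hence all $c_i\geq-1$, at most one $c_i$ equals $-1$, and in that case $\tau'$ vanishes on $\{y_i=0\}$. It follows that on $X'$ the $\mu_t$ converge to a measure carried by finitely many smooth real hypersurfaces $E'$ over $0$, and absolutely continuous on each of them.

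The complexification of $E'$ defines a valuation of the field $\C(z,\bar z)$ whose residue field has transcendence degree $2n-1$. Its restriction to $\C(z)$ is positive on the $z_j$, and has residue field of transcendence degree at least $(2n-1)-n$. By Zariski's lemma (\cite[Lemma 2.45]{KM}), such a valuation is a multiple of the order along a prime divisor $E$ on a smooth birational model $X$. We use one model for all $E'$.

The rational map from the complexification of $X'$ to $X$ is regular at the generic point of $E'$, and sends the complexification of $E'$ dominantly to $E$. Thus the map from $X'$ to $X$ is continuous at almost every point of $E'$, which gives the convergence. A nonzero holomorphic germ on $E$ pulls back to a nonzero real analytic germ on $E'$, which gives the last claim.
\end{pf}

Fix one of these divisors $E$. Choose rational functions $(\zeta,a)=(\zeta,a_1,\dots,a_m)$ which are local coordinates along a Zariski open set $E^0\subset E$, with $E=\{\zeta=0\}$. We may assume that near $E^0$ the map $\pi$ is an isomorphism off $E$. For $g\in\C[[z]]$ write
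\[
g\circ\pi=\sum_j g^{(j)}\zeta^j .
\]
The coefficient $g^{(j)}$ is a regular function on $E^0$ and depends only on the $j$-jet of $g$. If $g\circ\pi=0$, the chain rule shows that the same holds for all derivatives of $g$, so that $g=0$. Write the Taylor series of $\tau$ at $0$ as $\sum_\beta z^\beta\overline{g_\beta(z)}$, with $g_\beta\in\C[[z]]$. The Taylor expansion of $\tau\circ\pi$ along $E^0$ is then
\begin{align}\label{expansion}
\sum_{i,j}\tau^{ij}\zeta^i\bar\zeta^j,\qquad \tau^{ij}=\sum_{|\beta|\leq i}(z^\beta)^{(i)}\,\overline{g_\beta^{(j)}} .
\end{align}

\begin{Prop}\label{chart}
The lowest homogeneous part of (\ref{expansion}) is $|\zeta|^{2k}\tau_0(a,\bar a)$ for some integer $k\geq1$. Put $u_0=\log\tau_0$ and $\theta_0=dd^cu_0$. The open set
\[
E^+=\{\tau_0>0,\ \theta_0>0\}\subset E^0
\]
is dense in $E$ and has full $\mu_\infty$-measure in $E$. Each point of $E^+$ has a neighborhood in $X$ on which:
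\begin{itemize}
\item[(i)] $u=k\log|\zeta|^2+\tilde u$, where $\tilde u$ is smooth and equals $u_0$ on $E$;
\item[(ii)] the complement of $E$ lies in $U$, and $\F$ extends to a smooth foliation by holomorphic disks $a=A(\zeta,\sigma)$ with $A(0,\sigma)=\sigma$.
\end{itemize}
\end{Prop}
\begin{pf}
The expansion is not zero, by Lemma \ref{loj}. Its lowest part, of degree $d$ say, is the limit of $\varepsilon^{-d}\tau(\varepsilon\zeta,a)$, so its logarithm is plurisubharmonic. For fixed $a$, this logarithm minus $d\log|\zeta|$ is subharmonic and bounded above on $\C^*$, hence constant. This proves the first claim, and shows that $u_0$ is plurisubharmonic. By (S) and Proposition \ref{divisors}, $\mu_\infty$ does not charge $\{\tau_0=0\}$.

Near a point where $\tau_0>0$, the function $\tilde u=u-k\log|\zeta|^2$ is smooth in $(|\zeta|,\arg\zeta,a)$ and equals $u_0$ for $|\zeta|=0$. In the coordinates $(\log\zeta,a)$ all derivatives of $\tilde u-u_0$ are $O(|\zeta|)$. Hence $\mu_\infty$ is there a constant multiple of $\theta_0^m$. So $E^+$ has full measure. In particular it is not empty, and it is dense by real analyticity.

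Near a point of $E^+$ the kernel of $\theta$ is spanned by a field $\zeta\partial_\zeta+\sum e_j\partial_{a_j}$, where the $e_j$ are smooth in $(|\zeta|,\arg\zeta,a)$ and vanish for $|\zeta|=0$. Over each ray the leaves solve the equation $da/d|\zeta|=e/|\zeta|$, which is smooth up to $|\zeta|=0$. The initial value $\sigma$ of a leaf does not depend on the ray, because $\partial a/\partial\arg\zeta=O(|\zeta|)$. By uniqueness, the solutions with initial value $\sigma$ form a single valued graph $a=A(\zeta,\sigma)$. It is holomorphic in $\zeta$, and by the Cauchy formula on a fixed circle it is smooth in $(\zeta,\sigma)$. Thus $(\zeta,\sigma)$ are smooth coordinates.

On each punctured disk $\tilde u$ is bounded and harmonic, so the Poisson formula shows that $\tilde u$ is smooth. Finally $du\neq0$ along the disks for small $\zeta\neq0$, so these points lie in $U$.
\end{pf}

Let $\Omega_1$ be the union of the leaves which meet the neighborhoods of Proposition \ref{chart}, for all zeros $q$ and all divisors $E$. It is open. By Lemma \ref{cutoff}, $u_*(1_{\Omega_1}\mu)$ is a constant multiple of $dt$, and letting $t\to-\infty$ we see that the constant is $\kappa$. Thus $\Omega_1$ has full $\mu$-measure, and
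\begin{align}\label{dense}
\Omega_1\cap U\ \hbox{ is dense in }\ U .
\end{align}
Along a leaf of $\Omega_1$, the first integral $\sigma$ identifies the local leaf space with a germ of $(E^+,\theta_0)$.

Let $V$ be the span of the functions $g_\beta^{(k)}$. It is a finite dimensional space of rational functions on $E$. By (\ref{expansion}) and Hermitian symmetry, $\tau_0\in V\otimes\overline V$. Put
\[
{\mathcal H}=\{P/\tau_0:\ P\in V\otimes\overline V\ \hbox{real valued}\}.
\]

\begin{Prop}\label{compact}
There is a projective manifold $B$ birational to $E$ to which $\theta_0$ and all functions of ${\mathcal H}$ extend real analytically.
\end{Prop}
\begin{pf}
We first show that $|f|^2\leq C_f\,\tau_0$ for $f\in V$. By Proposition \ref{chart}(i), $\tau^{ij}=0$ for $j<k$. Polarizing (\ref{expansion}), we find that for $j<k$ and $a'\in E^0$ the series $\sum_\beta\overline{g_\beta^{(j)}(a')}z^\beta$ has zero pull-back, hence is zero. So every $g_\beta$ vanishes to order at least $k$ along $E$. This holds for each divisor of Proposition \ref{divisors}, with its own $k$.

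Let $g$ be a Taylor polynomial of $g_\beta$ of high order, and $\psi=\log|g|^2-u$. Then $\psi\leq C+|u|$, and $\psi$ is bounded above near every point of every $E^+$. Choose $c$ with $\psi<c$ on $\{t_0-1\leq u\leq t_0\}$. Let $\varphi$ be a smooth convex function which vanishes exactly on $(-\infty,c]$ and has $0\leq\varphi'\leq1$. Since $\theta^n=0$, for $0\leq\chi\in C_c^\infty(-\infty,t_0)$ we have
\[
\int\chi''(u)\,\varphi(\psi)\,d\mu=\int\chi(u)\,dd^c\varphi(\psi)\wedge\theta^m\geq0 .
\]
Hence $u_*(\varphi(\psi)\mu)=I(t)\,dt$, where $I\geq0$ is convex and vanishes on $(t_0-1,t_0)$. If $I\not\equiv0$, then $\int_t^{t_0}I$ grows at least like $t^2$ as $t\to-\infty$. But $\mu_\infty$ is carried by the sets $E^+$, so the two bounds on $\psi$ give
\[
\int_t^{t_0}I=|t|\int\varphi(\psi)\,d\mu_t=o(t^2).
\]
Therefore $I\equiv0$, and $\psi\leq c$ on $U\cap\{u<t_0\}$. Letting $\zeta\to0$ we get $|g_\beta^{(k)}|^2\leq e^c\tau_0$ on $E^+$, and so on $E^0$.

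Now choose $B$ so that the linear system $V$ has no base points on it. If $f_i$ is a basis of $V$, then $P/\sum|f_i|^2$ is real analytic on $B$ for every $P\in V\otimes\overline V$. For $P=\tau_0$ it is positive by what we have just shown. The claim follows.
\end{pf}

\section{Monge-Amp\`ere foliations of parabolic Stein manifolds are holomorphic}

The key step toward uniformization is the following:

\begin{Th}\label{holomorphic}
The foliation $\F$ is holomorphic on $\Omega_1$.
\end{Th}
\begin{pf}
Let $x\in\Omega_1$. A germ of complex hypersurface, transverse at some point to the leaf of $x$, defines by holonomy along a path a germ of complex structure on the local leaf space at $x$. This structure is compatible with $\theta$. Let ${\mathcal J}_x$ be the set of all germs obtained in this way.

For $l\geq1$ consider the real polynomials of degree at most $l$ on the vector space of $l$-jets at $x$ of endomorphism fields of the leaf space. Let $I_l(x)$ be the space of those which vanish on ${\mathcal J}_x$. The real algebraic group of $(l+1)$-jets of symplectomorphisms fixing $x$ acts linearly on these polynomials. Let $H_l(x)$ be the stabilizer of $I_l(x)$. By construction, holonomy preserves all these objects.

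\begin{Lem}\label{amenable}
For every $x\in\Omega_1$ and $l$ large, the image of $H_l(x)$ in $Sp(N_x)$ is amenable.
\end{Lem}

\noindent
We prove the Lemma below, and first deduce the Theorem. Fix $l$, and let $G$ be the corresponding jet group of $(\R^{2m},0)$. A Darboux chart at $x$ turns $(I_l(x),N^1_x)$ into a point $s(x)$ of a finite union $S$ of products of Grassmannians, on which $G$ acts algebraically. We may take $s(x)$ measurable, since countably many paths and transversals suffice to define $I_l$. Let $S'$ be the set of pairs $s=(I,W)\in S$ such that $W\neq0$ and the stabilizer of $s$ fixes a probability measure on ${\bf P}(W)$.

Orbits of real algebraic actions are locally closed, so there is a Borel set meeting each $G$-orbit once (\cite[\S\S2.1, 3.1 and Appendix A]{Zimmer}). On its intersection with $S'$ choose a fixed measure $\nu(s)$ by von Neumann's selection theorem. Extend this choice by $\nu(gs)=g_*\nu(s)$. The result is a universally measurable equivariant map on $S'$.

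Let $A_l=\{x\in\Omega_1:\ s(x)\in S'\}$, a measurable union of leaves. For $x\in A_l$ the chart carries $\nu(s(x))$ to a measure $\nu_x$ on ${\bf P}(N^1_x)$. By equivariance $\nu_x$ does not depend on the chart. It is parallel, because holonomy sends a Darboux chart to a Darboux chart with the same value of $s$. By Proposition \ref{recurrence}, $A_l$ has measure zero.

A closed subgroup of an amenable group is amenable, so by Lemma \ref{amenable} the sets $A_l$ cover $\Omega_1\cap\{N^1\neq0\}$. Thus the twist vanishes almost everywhere on $\Omega_1$, and by continuity everywhere.
\end{pf}

\noindent
{\bf Proof of Lemma \ref{amenable}.}
Identify the leaf space at $x$ with the germ of $E^+$ at a point $a_0$, and let $J_E$ be the complex structure of $E$. Write $b=\bar a$ and $p_j=\partial u_0/\partial b_j$, so that $\theta_0=i\sum dp_j\wedge db_j$. Power series will be centered at $(a_0,\bar a_0)$, and $\overline V$ is regarded as a space of holomorphic germs in $b$.

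\smallskip
{\sl Step 1. A system of equations for complex structures.}
Let $J$ be a smooth or formal complex structure at $a_0$, compatible with $\theta_0$. By positivity $T^{0,1}_J\cap T^{1,0}_{J_E}=0$. So there are unique fields $X_1,\dots,X_m$ of type $(0,1)$ for $J$ with $X_jb_k=\delta_{jk}$. Put
\[
w_\beta=(X_1+p_1)^{\beta_1}\cdots(X_m+p_m)^{\beta_m}1 .
\]
For each differential operator $L=\sum d_\beta(b)\partial_b^\beta$ with holomorphic coefficients which annihilates $\overline V$, define
\[
Q_L(J)=\sum d_\beta(b)\,w_\beta .
\]
The $X_j$ are obtained from the fields $\partial_{b_j}+iJ\partial_{b_j}$ by inverting a matrix. Hence each Taylor coefficient of $Q_L(J)$ is a rational function of a finite jet of $J$, whose denominator does not vanish at compatible structures.

The space $\overline V$ is the common kernel in $\C[[b]]$ of the operators $L$. To see this, choose a basis $\bar f_j$ of $\overline V$ and multi-indices $\beta_i$ with $\det(\partial^{\beta_i}\bar f_j)\neq0$ at $\bar a_0$. The bordered determinants are operators $L$. If they annihilate $g$, then $\partial^\beta g=\sum\lambda_j\partial^\beta\bar f_j$ for all $\beta$, with $\lambda_j$ independent of $\beta$. Differentiating shows that the $\lambda_j$ are constant.

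\smallskip
{\sl Step 2. Every $J\in{\mathcal J}_x$ satisfies $Q_L(J)=0$.}
Start from the neighborhood of $a_0$ given by Proposition \ref{chart}, and continue the first integral $\sigma$ to a thin tube about a path in the leaf. On the tube $b=\bar\sigma$ and $p=p(\sigma,\bar\sigma)$ are constant along the leaves. Let $\overline Z$ be a nonvanishing local $(0,1)$-field tangent to the leaves. There are $(0,1)$-fields $X_j$ with $X_jb_k=\delta_{jk}$, unique modulo $\overline Z$. The bracket $[\overline Z,X_j]$ has type $(0,1)$ and annihilates $b$, so it is a multiple of $\overline Z$.

Thus the $X_j$ act, without ambiguity, on smooth functions which are holomorphic along the leaves. The formulas of Step 1 therefore define such a function $Q_L$ on the tube. Its restriction to a transverse complex hypersurface is $Q_L(J)$, where $J$ is the structure defined by that hypersurface. By the identity theorem on each leaf, it suffices to show that $Q_L$ vanishes to infinite order at the points of $E^+$ near $a_0$.

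At such a point consider the Taylor series $\tilde u(\zeta,a,\bar\zeta,\bar a)$, and put
\[
K(\zeta,a,b)=\exp\tilde u(\zeta,a,0,b)=\sum_{i\geq k}\tau^{ik}(a,b)\,\zeta^{i-k}.
\]
By (\ref{expansion}), $K\in\C[[\zeta,a]]\otimes\overline V$. The functions $\partial\tilde u/\partial\bar a_j$ are antiholomorphic along the leaves. So their Taylor series in the variables $(\zeta,\bar\zeta,\sigma,\bar\sigma)$ do not contain $\zeta$. Setting $\bar\zeta=0$ in these series, which replaces $\bar a$ by $\bar\sigma$ and leaves $a$ unchanged, and comparing with $\zeta=\bar\zeta=0$, we get
\[
p_j=\frac{\partial\log K}{\partial b_j}(\zeta,a,\bar\sigma).
\]
The $X_j$ annihilate $\zeta$ and $a$. Hence formally $w_\beta=(K^{-1}\partial_b^\beta K)(\zeta,a,\bar\sigma)$, and $Q_L=K^{-1}LK=0$.

\smallskip
{\sl Step 3. The infinitesimal symmetries lie in ${\mathcal H}$.}
Truncation maps $H_{l+1}(x)$ into $H_l(x)$. Let $\mathfrak h$ be the inverse limit of their Lie algebras. We regard it as a Lie algebra, under the Poisson bracket, of real formal Hamiltonians vanishing to second order at $a_0$. Decreasing sequences of finite dimensional spaces stabilize. So for $l$ large the Lie algebra of $H_l(x)$ has the same image in $\mathfrak{sp}(N_x)$ as $\mathfrak h$.

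Let $f\in\mathfrak h$, and let $J_t$ be the pull-back of $J_E$ by its formal flow. The structure $J_E$ is the $C^\infty$ limit of those defined by the hypersurfaces $\{\zeta=\varepsilon\}$. Hence all $I_l(x)$ vanish at $J_E$, and therefore at $J_t$. By Step 2, the real and imaginary parts of each numerator found in Step 1 belong to some $I_l(x)$. Thus $Q_L(J_t)=0$ for every $L$.

The holomorphic coordinates of $J_t$ are $c=a+t\,\xi+O(t^2)$, where
\[
i\sum_j\frac{\partial^2u_0}{\partial a_j\partial b_k}\,\xi_j=\frac{\partial f}{\partial b_k}.
\]
In the formal coordinates $(c,b)$ we have $X_j=\partial/\partial b_j$. Since $\theta_0$ vanishes on pairs of these fields, $p_j=\partial S_t/\partial b_j$ for a series $S_t(c,b)$. Substituting $a=c-t\xi+O(t^2)$ in $p$, we see that we may take
\[
S_t(c,b)=u_0(c,b)+it\,f(c,b)+O(t^2).
\]
Now $Q_L(J_t)=e^{-S_t}Le^{S_t}$, so $e^{S_t}\in\C[[c]]\otimes\overline V$ by Step 1. Differentiating at $t=0$ gives $f\tau_0\in\C[[a]]\otimes\overline V$. Since $f\tau_0$ is real, it lies in $V\otimes\overline V$. Thus $f\in{\mathcal H}$.

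\smallskip
{\sl Step 4. Compactness.}
By Step 3 and Proposition \ref{compact}, $\mathfrak h$ is a finite dimensional space of real analytic functions on the compact manifold $B$. For $f,f_1\in\mathfrak h$, the identity
\[
\{f,f_1\}\,\theta_0^m=m\,df\wedge df_1\wedge\theta_0^{m-1}
\]
holds formally at $a_0$, hence on all of $B$. By Stokes' theorem
\[
\int_B\big(\{f,f_1\}f_2+f_1\{f,f_2\}\big)\theta_0^m=m\int_Bdf\wedge d(f_1f_2)\wedge\theta_0^{m-1}=0 .
\]
So $\int_Bf_1f_2\,\theta_0^m$ is an invariant positive definite product, and $\mathfrak h$ is the direct sum of an abelian algebra and a compact semisimple algebra. For $l$ large the image of $H_l(x)$ in $Sp(N_x)$ is a closed subgroup with finitely many components, whose Lie algebra is a quotient of $\mathfrak h$. Such a group is amenable (\cite[\S4.1]{Zimmer}).\hfill\rule{2mm}{2mm}\medbreak

\section{Parabolic Stein manifolds and algebraic cones}

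We write $h(y)=\sum h_{i\bar j}y_i\bar y_j$ for a Hermitian form, which may be indefinite. A germ of function has {\sl rank} $r$ if it equals $h(F)$, where $h$ is nondegenerate on $\C^r$ and $F$ is a holomorphic germ with linearly independent components. By polarization, the function determines the span of these components. So $F$ is unique up to a linear map, and it continues analytically along any path on which the function has rank $r$. Moreover, for multi-indices $\alpha_1,\dots,\alpha_r$,
\begin{align}\label{wronskian}
\det\big(\partial^{\alpha_i}\bar\partial^{\alpha_j}h(F)\big)=\det h\cdot\big|\det(\partial^{\alpha_i}F_j)\big|^2 ,
\end{align}
and the $\alpha_i$ can be chosen so that this is not zero at a given point.

We can now prove the main result.

\begin{Th}\label{main}
Let $\tau$ be a parabolic exhaustion of a connected Stein manifold $M$ of dimension $n>1$. There exist
\begin{itemize}
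\item an irreducible $n$-dimensional algebraic cone $Y\subset\C^r$,
\item a Hermitian form $h$, positive on $Y\setminus\{0\}$, such that $\log h$ is plurisubharmonic on the regular part of $Y$,
\item a unitary representation $\rho$ of $\pi_1(M)$ on $\C^r$ which preserves $Y$ and $h$,
\item a $\rho$-equivariant holomorphic map $F\colon\widetilde M\to Y$ with discrete fibers,
\end{itemize}
such that $\tau=h(F)$. In particular $\tau$ is real analytic, and $\F$ is the restriction of the singular holomorphic foliation of $M$ by the preimages of the lines of $Y$. Conversely, such data define a parabolic exhaustion whenever $h(F)$ is proper on $M$.

If $M$ is not Stein but $\tau$ has a finite nonempty zero set, the data still exist, with $F$ of generic rank $n$ in place of discrete fibers.
\end{Th}
\begin{pf}
{\sl Step 1. The local model.}
Near a point of $\Omega_1$ we have a first integral $\sigma$ with values in some $E^+$, obtained by continuation along the leaf. It is holomorphic by Theorem \ref{holomorphic}, and $\theta=\sigma^*\theta_0$. So $u-u_0\circ\sigma$ is pluriharmonic, and $\tau=|\xi|^2\,\tau_0\circ\sigma$ for a nonvanishing holomorphic function $\xi$. Write $\tau_0=h(f)$, with $h$ nondegenerate and $f_1,\dots,f_r\in V$ linearly independent. Then
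\[
\tau=h(F),\qquad F=\xi\cdot(f\circ\sigma).
\]
Thus $\tau$ has finite rank at every point of $\Omega_1$. Choose the zero and the divisor $E$ for which $r$ is largest.

Let $Y$ be the closure of $\C\cdot f(E^0)$. It is an irreducible algebraic cone which spans $\C^r$. It has dimension $n$, since $\theta_0>0$ on $E^+$, and $\log h$ is plurisubharmonic on its regular part. By the proof of Proposition \ref{compact}, $h(y)\geq c|y|^2$ on $Y$. The group $K$ of linear automorphisms which preserve $h$ and $Y$ preserves the bounded spanning set $Y\cap\{h\leq1\}$, so it is compact. We choose the linear coordinates so that $K\subset U(r)$.

Let $W$ be the component, containing our germ, of the open set where $\tau$ has rank $r$. On $W$ the map $F$ continues along all paths, with values in $Y$ and generic rank $n$. Its monodromy therefore lies in $K$. We claim that $W=M$. It suffices to show that $W$ contains every relatively compact coordinate ball ${\bf B}$ which meets it.

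\smallskip
{\sl Step 2. The complement of $W$ is thin.}
Let $W_0$ be a component of $W\cap{\bf B}$. On $W_0$ the function $D=\det(\tau_{j\bar k})$ is a Hermitian form in the $n\times n$ minors of $dF$, and is not identically zero. So it has a constant finite rank $r'\geq1$. By (\ref{wronskian}) there are minors of sizes $r$ and $r'$,
\[
\Delta_1=\det\big(\partial^{\alpha_i}\bar\partial^{\alpha_j}\tau\big),\qquad
\Delta_2=\det\big(\partial^{\gamma_i}\bar\partial^{\gamma_j}D\big),
\]
such that $\log|\Delta_1\Delta_2|$ is plurisubharmonic and not identically $-\infty$ on $W_0$. Both minors are smooth on ${\bf B}$. We show that $\Delta_1\Delta_2=0$ on ${\bf B}\cap\partial W_0$.

Suppose that $\Delta_1\Delta_2\neq0$ at $x\in{\bf B}$. Near $x$ the function $D$ vanishes nowhere to infinite order, so $U$ is dense there. By (\ref{dense}), so is $\Omega_1$. At these points of $\Omega_1$ the rank of $\tau$ is at most $r$ by maximality, and is exactly $r$ because $\Delta_1\neq0$. Define smooth functions $c_{\alpha i}$ near $x$ by solving
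\begin{align}\label{system}
\partial^\alpha\bar\partial^\beta\tau=\sum_ic_{\alpha i}\,\partial^{\alpha_i}\bar\partial^\beta\tau
\end{align}
for $\beta=\alpha_1,\dots,\alpha_r$. Where $\tau=h'(F')$ has rank $r$, these are the coefficients in $\partial^\alpha F'=\sum c_{\alpha i}\partial^{\alpha_i}F'$. So on a dense set they are holomorphic and (\ref{system}) holds for all $\beta$. By continuity both statements hold near $x$.

The invertible Hermitian matrix $T=(\partial^{\alpha_i}\bar\partial^{\alpha_j}\tau)$ therefore satisfies $\partial T=CT$, for a matrix $C$ of holomorphic $1$-forms. This implies $\partial C=C\wedge C$, so there is an invertible holomorphic matrix $\Phi$ with $\partial\Phi=C\Phi$. The Hermitian matrix $\Phi^{-1}T(\Phi^*)^{-1}$ is annihilated by $\partial$, hence is constant. By (\ref{system}) and its conjugate, $\tau=c_0Tc_0^*$, where $c_0$ is the row $(c_{0i})$. Thus $\tau$ has rank $r$ near $x$, and $x\notin\partial W_0$.

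It follows that $\log|\Delta_1\Delta_2|$, extended by $-\infty$ outside $W_0$, is plurisubharmonic on ${\bf B}$. Hence $W_0$ is dense in ${\bf B}$, and this extension is $\log|\Delta_1\Delta_2|$ itself. By (S), $A=\{\Delta_1\Delta_2=0\}$ is a proper analytic subset, and ${\bf B}\setminus A\subset W$.

\smallskip
{\sl Step 3. Extension across $A$.}
The multivalued map $F$ is bounded on ${\bf B}\setminus A$, since $c|F|^2\leq\tau$. Near a smooth point of a hypersurface component of $A$, write $A=\{z_1=0\}$. The local monodromy lies in $K$, so it is diagonalizable, with $h$-orthogonal eigenspaces. Decomposing $F$ accordingly, we get
\[
F=\sum_{0\leq\lambda<1}z_1^\lambda F_\lambda,\qquad \tau=\sum_\lambda|z_1|^{2\lambda}h(F_\lambda),
\]
where the $F_\lambda$ are holomorphic across $A$ because $F$ is bounded. The $j$-th Fourier coefficient in $\arg z_1$ of a smooth function has an asymptotic expansion in the powers $|z_1|^{|j|+2l}$, $l\geq0$. The term of index $\lambda$ contributes the powers $|z_1|^{2\lambda+|j|+2l}$. Hence $h(F_\lambda)\equiv0$ for $\lambda\neq0$.

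But $h$ is nondegenerate on each eigenspace and the components of $F$ are linearly independent. So only $\lambda=0$ occurs. These local loops generate $\pi_1({\bf B}\setminus A)$ up to conjugacy. Thus $F$ is single valued, and it extends to ${\bf B}$ by Riemann's theorem. This proves $W=M$, and gives $F$ and $\rho\colon\pi_1(M)\to K$.

\smallskip
{\sl Step 4. The fibers.}
The points at which the fiber of $F$ has positive dimension form a closed invariant set, which descends to a closed set $\Sigma\subset M$. Suppose that $M$ is Stein and that $\Sigma\cap\{\tau=c\}$ is not empty. A strictly plurisubharmonic function attains its maximum on this compact set. The set contains a positive dimensional analytic germ through the maximum point, which is a contradiction.

The converse holds because $\log h$ is harmonic on the punctured lines of $Y$.
\end{pf}

\begin{Cor}\label{cover}
A connected Stein manifold of dimension $n>1$ with finite fundamental group has a parabolic exhaustion if and only if it admits a finite holomorphic map onto $\C^n$.
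\end{Cor}
\begin{pf}
Suppose that $M$ has a parabolic exhaustion. The image of $\rho$ is finite. By Noether normalization of the graded ring of invariants, there are $n$ invariant homogeneous polynomials $P_j$ of positive degree with no common zero on $Y\setminus\{0\}$. The map $P\circ F$ descends to $M$ and is proper. It is finite since $M$ is Stein, and therefore onto. The converse is the basic example.
\end{pf}

\noindent
{\bf Remark 1.} If $dd^c\tau>0$ at one zero of $\tau$, then $F$ is an immersion there. The cone $Y$ then contains an $n$-dimensional linear space, so $Y=\C^n$ and $\tau=|F|^2$ in suitable coordinates. If $dd^c\tau>0$ everywhere, then $F$ is a local isometry from a complete manifold to $\C^n$, hence a biholomorphism. The deck group fixes $F^{-1}(0)$, so it is trivial. This is the unbounded case of Stoll's theorem.

\medskip
\noindent
{\bf Remark 2.} The monodromy cannot be avoided. On $R=\C\setminus\{1,2\}$ consider the multivalued function $f=z(z-1)^{-1/3}(z-2)^{-1/3}$, whose modulus is proper. Take any flat unitary bundle of rank $n-1$ over $R$. Its total space is biholomorphic to $R\times\C^{n-1}$, and $\tau=|f|^2+|v|^2$ is a parabolic exhaustion of it. The leaves are the graphs of $f$ times a flat section. For $n\geq3$ and generic monodromy, the generic leaf is the universal cover of $R$, which is a disk.

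\medskip
\noindent
{\bf Remark 3.} The hypotheses of Theorem \ref{main} cannot be dropped. A high power of a complex norm on $\C^n$, smooth but not real analytic off $0$, satisfies the equation and has any prescribed finite order of differentiability. So $C^\infty$ regularity is needed at the zeros.

To see that the zero set must be finite, take a non-isotrivial family of elliptic curves over $R$. Let $\Lambda$ be a symmetric, relatively ample line bundle on it, trivialized along the zero section. Its canonical metric has semipositive curvature of rank one, whose kernel is the foliation by the sections with constant real period coordinates. That foliation is not holomorphic, because the periods vary. On the total space of $\Lambda^{-1}$, the function $\tau=|f|^2+\|\xi\|^2$ is a real analytic parabolic exhaustion which vanishes on an elliptic curve. Its leaves project onto the sections above, so its Monge-Amp\`ere foliation is not holomorphic.

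\end{document}
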